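\documentclass[11pt,letterpaper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\kk}{\mathscr{K}}
\newcommand{\dd}{\mathscr{D}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\av}[1]{\langle #1 \rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{The $\ell^p$ norm of discrete singular integrals for large $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

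\keywords{Discrete singular integrals, Calder\'on--Zygmund operators, sharp inequalities}
\subjclass[2020]{Primary: 42B20. Secondary: 42A50, 47A30, 39A12.}

\begin{abstract}
Let $T$ be any singular integral operator on $\R^d$ with a smooth homogeneous kernel. We prove that a discretization of $T$ has exactly the same norm on $\ell^p$ as $T$ has on $L^p(\R^d)$ for all sufficiently large $p$ and their conjugate exponents. We only assume that the two kernels agree at infinity at a power rate and that the discrete operator and its transpose act correctly on constants. The mesh may be irregular, and the norm of $T$ need not be known. For periodic discretizations the condition on constants is also necessary. In particular, in every dimension the sampled Riesz transforms have norm $\cot\frac{\pi}{2p^*}$ for such $p$.
\end{abstract}

\maketitle

\section{Introduction and statement of main result}

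Let $K \colon \R^d \setminus \{0\} \to \C$ be smooth, homogeneous of degree $-d$, of mean zero on the unit sphere, and not identically zero. Given $\kappa \in \C$, we consider the singular integral
\begin{equation}\label{eq:T}
 T f(x) = \kappa f(x) + \operatorname{p{.}v{.}} \int_{\R^d} K(y) f(x - y) \, dy
\end{equation}
and its discrete analogues
\[
 \kk a_n = \sum_{m \in \Z^d} k(m) a_{n - m} ,
\]
where $k$ resembles $K$ at infinity. We write $\norm{\cdot}_p$ for operator norms on $L^p$ and $\ell^p$, and $p^* = \max\{p, \frac{p}{p-1}\}$. Rescaling gives $\norm{T}_p \le \norm{\kk}_p$. The question whether equality holds goes back to Titchmarsh~\cite{Tit26,Tit27}, and it has been studied one operator at a time.

For the Hilbert transform $H$, whose norm is $\cot\frac{\pi}{2p^*}$ by~\cite{Pic}, Ba\~nuelos and Kwa\'snicki proved equality for $k(n) = \frac{1}{\pi n}$ and all $p$ in~\cite{BK19}. They treated the Riesz--Titchmarsh kernel $k(n) = \frac{1}{\pi (n + 1/2)}$ for even $p^*$ in~\cite{BK24}. Long~\cite{Lon} has now settled that kernel for all $p$, together with the other real shifts considered by Laeng~\cite{Lae}. In higher dimensions, Domelevo and Petermichl~\cite{DP} found sharp bounds for second order Riesz transforms built from the discrete Laplacian.

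In these results the norm of $T$ was known beforehand, and the discrete kernel had to be of a special form. We show that neither is needed when $p^*$ is large.

\begin{theorem}\label{thm:main}
Suppose that, for some $\delta, M > 0$,
\[
 |k(n) - K(n)| \le M |n|^{-d-\delta} \quad (n \ne 0), \qquad \lim_{\rho \to \infty} \sum_{|n| < \rho} k(n) = \kappa .
\]
Then there is $p_0 < \infty$ such that
\[
 \norm{\kk}_p = \norm{T}_p \qquad \text{whenever } p^* \ge p_0 .
\]
For these $p$ the norm of $\kk$ is not attained.
\end{theorem}

The limit exists whenever the first condition holds, so the second condition merely identifies $\kappa$. The theorem covers every Riesz transform of higher order, whatever its norm may be. For $d = 1$ it covers every complex shift $k(n) = \frac{\sin \pi t}{\pi (n + t)}$, $t \notin \Z$, for which $T = \cos(\pi t) I + \sin(\pi t) H$, and also the discrete Hilbert transform of Petrov~\cite{Pet}. The Riesz transforms have norm $\cot\frac{\pi}{2p^*}$ by~\cite{BW,IM}, so we obtain the following.

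\begin{corollary}\label{cor:riesz}
Let $c_d = \Gamma(\frac{d+1}{2}) \pi^{-(d+1)/2}$, $k(0) = 0$ and $k(n) = c_d n_1 |n|^{-d-1}$ for $n \ne 0$. Then $\norm{\kk}_p = \cot\frac{\pi}{2p^*}$ for all $p^* \ge p_0(d)$.
\end{corollary}

Ba\~nuelos, Kim and Kwa\'snicki~\cite{BKK} proved this equality up to an additive constant depending on $d$, and conjectured it for all $p$ and $d$. In that form it fails in high dimensions, since $\norm{\kk}_p \ge c_d \to \infty$; see Shao, Tang and Xu~\cite{STX} for the dependence on $d$. Thus a threshold is unavoidable in Theorem~\ref{thm:main}, and it cannot be chosen independently of the kernel. Our proof gives no usable value of $p_0$, and it does not decide whether equality holds for smaller $p^*$.

Translation invariance of the discretization turns out to be irrelevant. Let $U$ be the integral operator on $\R^d$ with a measurable kernel $u$ such that
\begin{equation}\label{eq:u}
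 \bigl| u(x, y) - K(x - y) \ind_{\{|x - y| \ge 1\}} \bigr| \le M (1 + |x - y|)^{-d-\delta} .
\end{equation}
Since $K$ has mean zero on spheres, the limits
\[
 U1(x) = \lim_{\rho \to \infty} \int_{|y - x| < \rho} u(x, y) \, dy , \qquad U^t 1(y) = \lim_{\rho \to \infty} \int_{|x - y| < \rho} u(x, y) \, dx
\]
exist and are bounded. We call $u$ \emph{periodic} if $u(x + n, y + n) = u(x, y)$ for all $n$ in a lattice of full rank.

\begin{theorem}\label{thm:general}
Let $u$ satisfy~\eqref{eq:u}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose that $U1 = U^t1 = \kappa$ almost everywhere. Then $\norm{U}_p \ge \norm{T}_p$ for every $p \in (1, \infty)$. There is $p_0$, depending only on $T$, $\delta$ and $M$, such that for $p^* \ge p_0$ equality holds and the norm of $U$ is not attained.
\item Suppose that $u$ is periodic, $U1$ has mean $\kappa$, and $U1$ or $U^t1$ is not almost everywhere constant. Then $\norm{U}_p > \norm{T}_p$ for every $p \in (1, \infty)$.
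\end{enumerate}
\end{theorem}

For periodic kernels this is a dichotomy: the two norms agree either for all large $p^*$ or for no $p$, and the constant function decides which. Part~(i) also shows that for large $p^*$ the truncated singular integrals have the same norm as the principal value.

To state the discrete form, let $\{Q_i\}$ be a partition of $\R^d$ into measurable sets of positive measures $w_i$ and uniformly bounded diameters. Fix points $x_i \in Q_i$.

\begin{corollary}\label{cor:mesh}
Suppose that
\[
 \bigl| k_{ij} - K(x_i - x_j) \ind_{\{|x_i - x_j| \ge 1\}} \bigr| \le M (1 + |x_i - x_j|)^{-d-\delta}
\]
and that for every $i$,
\[
 \lim_{\rho \to \infty} \sum_{j : |x_j - x_i| < \rho} k_{ij} w_j = \lim_{\rho \to \infty} \sum_{j : |x_j - x_i| < \rho} k_{ji} w_j = \kappa .
\]
Then, for all large $p^*$, the operator $\kk a_i = \sum_j k_{ij} a_j w_j$ has norm $\norm{T}_p$ on the weighted space $\ell^p(w)$, and this norm is not attained.
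\end{corollary}

For example, the sums vanish by threefold symmetry when a planar Riesz kernel is sampled at the vertices of the hexagonal tiling. If $K$ is even, one can sample it on any separated and relatively dense set, use the Voronoi cells, and meet both conditions by choosing the diagonal entries.

The main ingredient is a self-improving property of the sharp $L^p$ inequality, which holds for every operator~\eqref{eq:T}.

\begin{theorem}\label{thm:improved}
For every $\lambda \ge 1$ there is $p_1 > 1$ such that, for $1 < p \le p_1$ and $f \in L^p(\R^d)$,
\[
 \int_{\R^d} \max\bigl\{ |Tf|^p, \lambda |f|^p \bigr\} \le \norm{T}_p^p \int_{\R^d} |f|^p .
\]
\end{theorem}

Section~\ref{sec:pre} collects elementary estimates and reduces the discrete statements to Theorem~\ref{thm:general}. Section~\ref{sec:hist} records the origin of our tools, and Section~\ref{sec:idea} outlines the argument. We prove Theorem~\ref{thm:improved} in Section~\ref{sec:entropy}, use it to control oscillations in Section~\ref{sec:energy}, and finish the proof of Theorem~\ref{thm:general} in Section~\ref{sec:remainders}.

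\section{Preliminaries}
\label{sec:pre}

Decreasing $\delta$ weakens our assumptions, so we suppose that $0 < \delta < 1$. The letter $C$ denotes constants that depend only on $T$ and $\delta$, and $C_M$ may also depend on $M$. \emph{These constants do not depend on $p$.} We use the bilinear pairing $\av{f, h} = \int f h$. The transpose $T^t$ is again of the form~\eqref{eq:T}, with kernel $K(-x)$ and the same $\kappa$.

\begin{lemma}\label{lem:reduction}
Theorem~\ref{thm:general}\textup{(i)} implies Corollary~\ref{cor:mesh} and Theorem~\ref{thm:main}.
\end{lemma}

\begin{proof}
Set $u = k_{ij}$ on $Q_i \times Q_j$. Since $|\nabla K(x)| \le C |x|^{-d-1}$, this kernel satisfies~\eqref{eq:u} with a larger $M$. For $x \in Q_i$, the integral defining $U1(x)$ and the corresponding sum differ only on a shell of bounded width, hence by $O(1/\rho)$. So $U1 = \kappa$, and similarly $U^t1 = \kappa$. The operator $U$ averages over cells, applies $\kk$, and regards the result as a step function. Therefore $\norm{U}_p = \norm{\kk}_p$, and $U$ attains its norm if $\kk$ does. Theorem~\ref{thm:main} is the case of unit cubes and $k_{ij} = k(i - j)$.
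\end{proof}

The operator $T$ is a Fourier multiplier whose symbol $m$ is smooth and homogeneous of degree zero on $\R^d \setminus \{0\}$. We write $N_p = \norm{T}_p^p$. There is $c_0 > 0$ such that
\begin{equation}\label{eq:growth}
 N_p \ge \frac{c_0}{p - 1} , \qquad \norm{T}_p \le \frac{C}{p - 1} \qquad (1 < p \le \tfrac32) .
\end{equation}
The upper bound and the properties of $m$ are classical; see~\cite[Chapters~2 and~5]{Gra}. For the lower bound, apply $T$ to the indicator of the unit ball. The result is a positive multiple of $K(x)$ plus $O(|x|^{-d-1})$, so it is comparable with $|x|^{-d}$ far out in some open cone.

Let $P_s f = \mu_s * f$, where $\mu_s$ is the isotropic stable density with Fourier transform $\exp(-s |\xi|^\delta)$, and let $P_0 = I$. Then $P_s P_t = P_{s+t}$, and by~\cite{BG},
\begin{equation}\label{eq:stable}
 C^{-1} \mu_s(x) \le s \, (s^{1/\delta} + |x|)^{-d-\delta} \le C \mu_s(x) .
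\end{equation}
In particular, $\mu_t$ and $\mu_s$ are comparable when $s/2 \le t \le 2s$.

\begin{lemma}\label{lem:kernels}
Let $s > 0$ and $|h| \le s^{1/\delta}$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $|\mu_s(x + h) - \mu_s(x)| \le C |h| s^{-1/\delta} \mu_s(x)$.
\item The functions $T\mu_{2s} - T\mu_s$ and $T\mu_s(\cdot + h) - T\mu_s$ have integral zero and are bounded in modulus by $C \mu_s$.
\item If $u$ satisfies~\eqref{eq:u}, then $U = T P_1 + R$, where the kernel $r$ of $R$ satisfies $|r(x, y)| \le C_M \mu_1(x - y)$ and
\[
 \int r(x, y) \, dy = U1(x) - \kappa , \qquad \int r(x, y) \, dx = U^t1(y) - \kappa .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling, let $s = 1$. Suppose that a symbol $\sigma$ satisfies $|\partial^\alpha \sigma(\xi)| \le C_\alpha |\xi|^{\delta - |\alpha|}$ for all $\alpha$. Its smooth dyadic piece at $|\xi| \approx 2^j$ has a kernel bounded by $C 2^{j(d + \delta)} (1 + 2^j |x|)^{-d-2}$. Summing over $j \in \Z$, we see that the kernel of $\sigma$ is $O(|x|^{-d-\delta})$ away from the origin. If $\sigma$ is also integrable, its kernel is bounded. It is then dominated by $C \mu_1$ and has integral $\sigma(0) = 0$. We apply this to
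\[
 \xi_j e^{-|\xi|^\delta} , \qquad m(\xi) (e^{-2|\xi|^\delta} - e^{-|\xi|^\delta}) , \qquad m(\xi) e^{-|\xi|^\delta} (e^{i h \cdot \xi} - 1) ,
\]
and obtain $|\nabla \mu_1| \le C \mu_1$, hence (a), as well as (b).

The function $T\mu_1$ is bounded, and the symbol $m(\xi)(e^{-|\xi|^\delta} - 1)$ shows that $T\mu_1 - K = O(|x|^{-d-\delta})$. This gives the bound for $r(x, y) = u(x, y) - T\mu_1(x - y)$. Finally, if $B_\rho$ is the ball of radius $\rho$ about the origin, then
\[
 \int_{B_\rho} T\mu_1 = \av{\mu_{\rho^{-\delta}}, T^t \ind_{B_1}} \to \kappa \qquad (\rho \to \infty) ,
\]
because $T^t \ind_{B_1}$ lies in $L^2$, is continuous at $0$ and equals $\kappa$ there.
\end{proof}

For $1 < p \le 2$, $z, w \in \C$ and $r, t \ge 0$ we set
\begin{gather*}
 J(z) = |z|^{p-2} z , \qquad V(z) = |z|^{p/2 - 1} z , \qquad G(r, t) = t^2 (r + t)^{p-2} , \\
 B(z, w) = |z + w|^p - |z|^p - p \re\bigl( \overline{J(z)} w \bigr) ,
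\end{gather*}
with $J(0) = V(0) = G(0, 0) = 0$. The function $G(r, \cdot)$ is increasing. It is convex, because its second derivative is $(r + t)^{p-4} (2 r^2 + 4 (p-1) r t + p (p-1) t^2)$. Moreover, $G(r, t) \le t^p$, and since $G(r, t)/t^2$ decreases in $t$,
\begin{equation}\label{eq:doubling}
 G(r, t + t') \le 2 G(r, t) + 2 G(r, t') , \qquad G(r, L t) \le L^2 G(r, t) \quad (L \ge 1) .
\end{equation}

\begin{lemma}\label{lem:pointwise}
Uniformly in $p \in (1, 2]$,
\begin{gather}
 (p - 1) |w|^2 \int_0^1 (1 - \tau) (|z| + \tau |w|)^{p-2} d\tau \le B(z, w) \le C G(|z|, |w|) , \label{eq:B} \\
 C^{-1} G(|z|, |w|) \le |V(z + w) - V(z)|^2 \le C G(|z|, |w|) , \label{eq:V} \\
 t \, |J(z + w) - J(z)| \le C G(|z|, t) + C G(|z|, |w|) , \label{eq:young} \\
 G(|z|, t) \le 2 G(|z + w|, t) + C |V(z + w) - V(z)|^2 . \label{eq:shift}
\end{gather}
\end{lemma}

\begin{proof}
For $0 < \alpha \le 1$, the differential of $F_\alpha(z) = |z|^{\alpha - 1} z$ is symmetric, with eigenvalues $\alpha |z|^{\alpha - 1}$ and $|z|^{\alpha - 1}$. Integration along a segment gives the lower bounds in~\eqref{eq:B} and~\eqref{eq:V}. We also have
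\[
 |F_\alpha(z + w) - F_\alpha(z)| \le 6 |w| (|z| + |w|)^{\alpha - 1} .
\]
This follows from the bound on the differential if $|w| \le |z|/2$, and from the triangle inequality otherwise. It yields the upper bounds in~\eqref{eq:B} and~\eqref{eq:V}.

The function $\varphi(t) = t (|z| + t)^{p-2}$ increases, so $t \varphi(|w|) \le t \varphi(t) + |w| \varphi(|w|)$, and~\eqref{eq:young} follows. For~\eqref{eq:shift}, use monotonicity and~\eqref{eq:V} if $t \le |w|$. If $t > |w|$, use $|z + w| + t \le 2 (|z| + t)$.
\end{proof}

\section{Historical remarks}
\label{sec:hist}

The earlier sharp discrete inequalities come from exact identities. These are martingale representations in~\cite{BK19,BKK,DP}, a product rule in~\cite{BK24}, and a spectral identity for matrices in~\cite{Lon}. Such identities can reach exponents close to $2$, which our method cannot. On the other hand, they are destroyed by a general perturbation of the kernel.

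Our result is closer in spirit to the theorem of Brezis and Marcus~\cite{BM}, according to which the best constant in Hardy's inequality is unaffected by a lower order term below a threshold. For us the threshold tends to infinity with $p^*$. The conditions on $U1$ and $U^t1$, and the telescoping sum in Lemma~\ref{lem:bilinear}, are modelled on the $T(1)$ theorem of David and Journ\'e~\cite{DJ}.

The other tools are also familiar. Inserting rapidly oscillating functions is a transference device of Bourgain~\cite{Bou}, used for sharp multiplier bounds by Geiss, Montgomery-Smith and Saksman~\cite{GMS}. Lemma~\ref{lem:critical} combines the reverse H\"older inequality of Coifman and Fefferman~\cite{CF} with a rearrangement argument in the manner of O'Neil and Weiss~\cite{OW}. Inequalities such as those of Lemma~\ref{lem:pointwise} are standard in the theory of the $p$-Laplacian; see~\cite{DE}.

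\section{Idea of the proof}
\label{sec:idea}

By duality we may let $p$ tend to $1$. Write $U = T P_1 + R$. The remainder $R$ is bounded uniformly in $p$, while $N_p$ is of order $1/(p-1)$. This alone is not enough, because we must absorb $R$ with no loss at all.

The smoothing operator $P_1$ provides a reserve, namely the gap $N_p (\norm{f}_p^p - \norm{P_1 f}_p^p)$ in Jensen's inequality. The modulus of convexity of $|z|^p$ is of order $p - 1$, which cancels the size of $N_p$. So, to second order, an oscillation of $f$ of size $t$ earns about $|P_1 f|^{p-2} t^2$. The same oscillation, passed through $R$, costs about $|T P_1 f|^{p-2} t^2$. The reserve therefore wins by a large factor where $|T P_1 f|$ is much larger than $|P_1 f|$. Theorem~\ref{thm:improved} supplies a second reserve on the remaining set.

There is also a term linear in $R f$. The two cancellation conditions turn it into a sum of quadratic terms over all scales, with geometrically decaying weights. We close the argument by showing that the total reserve grows slowly from one scale to the next.

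It remains to explain why Theorem~\ref{thm:improved} holds when $\norm{T}_p$ is unknown. For the conjugate function $\tilde\sigma$ of a real function $\sigma$ with $|\sigma| \le 1$, the function $\exp(\gamma \tilde\sigma)$ is integrable for $\gamma < \frac\pi2$, but need not be for $\gamma = \frac\pi2$. At the same time, $(p - 1) \norm{H}_p \to \frac2\pi$. We show that uniform exponential integrability fails in this way for every $T$, at the exponent determined by the growth of its norm. The reason is that such integrability is an open condition. Its failure produces a periodic pattern which, inserted into $f$, improves the ratio $\norm{Tf}_p / \norm{f}_p$ wherever $|Tf|$ is not much larger than $|f|$.

\section{Exponentials and entropy}
\label{sec:entropy}

Let
\[
 b = \limsup_{p \to 1} \, (p - 1) \norm{T}_p .
\]
By~\eqref{eq:growth}, $\norm{T}_p^{p-1} \to 1$, so $b = \limsup_{p \to 1} (p-1) N_p$ and $0 < b < \infty$. Let $T_0$ be the multiplier on $\T^d = \R^d / \Z^d$ with symbol $m(n)$ for $n \ne 0$ and $0$ for $n = 0$. We write $\av{f}_Q$ for the average of $f$ over $Q$.

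We use the following form of the reverse H\"older inequality~\cite{CF}; see also~\cite[Chapter~7]{Gra}. If $w > 0$ and $\av{w}_Q \av{w^{-1}}_Q \le C_1$ for all cubes $Q$, then $\av{w^{1+\eta}}_Q \le C_2 \av{w}_Q^{1+\eta}$ for all cubes, where $\eta > 0$ and $C_2$ depend only on $C_1$ and $d$.

\begin{lemma}\label{lem:critical}
We have
\[
 \sup_{|\sigma| \le 1} \int_{\T^d} \exp\bigl( b^{-1} \re T_0^t \sigma \bigr) = \infty .
\]
\end{lemma}

\begin{proof}
Suppose that the supremum is finite, and write $S = T^t$. In this proof constants may also depend on the supremum.

\emph{Step 1.} Let $\sigma \in L^2(\R^d)$ with $|\sigma| \le 1$, and let $Q = [-\frac1{20}, \frac1{20}]^d$. Put $\sigma_1 = \sigma \ind_{2Q}$ and $\sigma_2 = \sigma_1 - \sigma_1(\cdot - v)$, where $v = (\frac14, 0, \ldots, 0)$. Then $\sigma_2$ has mean zero, is supported in $(-\frac12, \frac12)^d$, and satisfies $|\sigma_2| \le 1$.

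The function $\sigma - \sigma_2$ is bounded by $2$ and vanishes on $2Q$. By the smoothness of $K$, on $Q$ the function $S(\sigma - \sigma_2)$ is within $C$ of a constant $z_Q$. Next, $S\sigma_2 = O(|x|^{-d-1})$ at infinity, so $S\sigma_2$ is integrable. Comparing Fourier coefficients, we find that
\[
 \sum_{n \in \Z^d} S\sigma_2(\cdot + n) = T_0^t \sigma_3 ,
\]
where $\sigma_3$ is the periodization of $\sigma_2$. On $Q$ the terms with $n \ne 0$ contribute at most $C$. Hence $|S\sigma - z_Q - T_0^t \sigma_3| \le C$ on $Q$. Our assumption, applied to $\pm \sigma_3$, gives
\[
 \bigl\langle \exp\bigl( \pm b^{-1} \re(S\sigma - z_Q) \bigr) \bigr\rangle_Q \le C .
\]
By translation and dilation invariance, such a bound holds for every cube.

\emph{Step 2.} Consequently $w = \exp(b^{-1} \re S\sigma)$ satisfies $\av{w}_Q \av{w^{-1}}_Q \le C$, uniformly in $\sigma$ and $Q$. By Jensen's inequality, $\av{w}_Q \le C \exp \av{\log w}_Q$. The reverse H\"older inequality now yields $\eta > 0$ such that
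\[
 \bigl\langle \exp\bigl( (1 + \eta) b^{-1} \re(S\sigma - \av{S\sigma}_Q) \bigr) \bigr\rangle_Q \le C .
\]
Choose $n$ so large that $\gamma = (1 + \eta) b^{-1} \cos\frac\pi n$ exceeds $b^{-1}$. Multiplying $\sigma$ by each $n$-th root of unity and adding the resulting inequalities, we obtain
\begin{equation}\label{eq:bmo}
 \bigl\langle \exp\bigl( \gamma |S\sigma - \av{S\sigma}_Q| \bigr) \bigr\rangle_Q \le C .
\end{equation}

\emph{Step 3.} Suppose that $|\sigma| \le \ind_E$ with $|E| < \infty$, so that $\norm{S\sigma}_2^2 \le C |E|$. The Calder\'on--Zygmund decomposition of $|S\sigma|^2$ at height $1$ gives disjoint cubes of total measure at most $C |E|$. On each of them $|\av{S\sigma}_Q| \le 2^{d/2}$, and outside them $|S\sigma| \le 1$ almost everywhere. By~\eqref{eq:bmo},
\[
 \int_{\{|S\sigma| > 1\}} \exp(\gamma |S\sigma|) \le C |E| .
\]
Let $X$ be a set of measure $t$. Using Jensen's inequality if $t \le |E|$, and the $L^2$ bound otherwise, we get
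\begin{equation}\label{eq:restricted}
 \av{|S\sigma|}_X \le \gamma^{-1} \log_+ \frac{|E|}{t} + C \min\biggl\{ 1, \Bigl(\frac{|E|}{t}\Bigr)^{1/2} \biggr\} .
\end{equation}

\emph{Step 4.} An integrable simple function can be written as $f = \int_0^\infty \sigma_\tau \, d\tau$ with $|\sigma_\tau| = \ind_{\{|f| > \tau\}}$. We integrate~\eqref{eq:restricted} in $\tau$ and take the supremum over $X$. In terms of decreasing rearrangements, this gives
\[
 (Sf)^*(t) \le \gamma^{-1} \int_1^\infty f^*(t v) \frac{dv}{v} + C \int_0^1 f^*(t v) \frac{dv}{\sqrt v} .
\]
By Minkowski's inequality, $\norm{S}_q \le q/\gamma + C$ for $q \ge 4$. Since $\norm{T}_p = \norm{S}_q$ for $q = \frac{p}{p-1}$, it follows that $b \le 1/\gamma < b$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:entropy}
For every $\Lambda > 0$ there is a smooth positive function $F$ on $\T^d$ with $\int F = 1$ and
\[
 \norm{T_0 F}_1 > b \int_{\T^d} F \log F + \Lambda .
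\]
\end{corollary}

\begin{proof}
Choose $|\sigma| \le 1$ such that $h = \re T_0^t \sigma$ satisfies $Z = \int e^{h/b} > e^{\Lambda/b}$. By passing to Fej\'er means and using Fatou's lemma, we may assume that $\sigma$ is a trigonometric polynomial. For $F = e^{h/b}/Z$ we have
\[
 \norm{T_0 F}_1 \ge \re \int \sigma \, T_0 F = \int F h = b \int F \log F + b \log Z . \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:insertion}
If $f, h \in L^p(\R^d)$ and $\phi \in C^\infty(\T^d)$ has mean zero, then
\[
 \int_{\T^d} \int_{\R^d} |Tf(x) + h(x) T_0 \phi(y)|^p \, dx \, dy \le N_p \int_{\T^d} \int_{\R^d} |f(x) + h(x) \phi(y)|^p \, dx \, dy .
\]
\end{lemma}

\begin{proof}
By density, assume that $\hat h \in C_c^\infty$ and that $\phi$ is a trigonometric polynomial. For $n \ne 0$, the function $m(\xi + 2\pi L n)$ converges to $m(n)$ as $L \to \infty$, smoothly on the support of $\hat h$. Hence $T$ maps $f(x) + h(x) \phi(L x + y)$ to
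\[
 Tf(x) + h(x) T_0\phi(L x + y) + o(1) ,
\]
where the error tends to zero in $L^p(dx)$ uniformly in $y$. Apply the $L^p$ bound for $T$ and integrate the $p$-th powers over $y$. The main terms then do not depend on $L$, and we let $L \to \infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:improved}]
Fix $F$ from Corollary~\ref{cor:entropy} with $\Lambda = 2\lambda + 1$. Since $\int F \log F \ge 0$, we have $\norm{T_0 F}_1 - \lambda \ge 1$. Apply Lemma~\ref{lem:insertion} with $\phi = F - 1$ and $h = f \ind_X$, where $X = \{|Tf|^p < \lambda |f|^p\}$. For $x \in X$ we have $|Tf(x)| \le \lambda |f(x)|$, and so
\[
 \int_{\T^d} |Tf(x) + f(x) T_0 F(y)|^p \, dy \ge \bigl( \norm{T_0 F}_1 - \lambda \bigr) |f(x)|^p .
\]
Therefore
\[
 \int_{\R^d \setminus X} |Tf|^p + \Bigl( \norm{T_0 F}_1 - \lambda - N_p \bigl( \norm{F}_p^p - 1 \bigr) \Bigr) \int_X |f|^p \le N_p \int_{\R^d} |f|^p .
\]
As $p \to 1$, we have $(\norm{F}_p^p - 1)/(p - 1) \to \int F \log F$. By the definition of $b$, the coefficient of $\int_X |f|^p$ exceeds $\lambda$ for all $p$ close to $1$, independently of $f$.
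\end{proof}

\section{Gaps and energies}
\label{sec:energy}

From now on $1 < p \le \frac32$, unless stated otherwise. Fix $f \in L^p(\R^d)$. For $s \in \dd = \{1, 2, 4, \ldots\}$ we set $f_s = P_s f$ and $g_s = T f_s$, and we define the \emph{gap} and the \emph{energy} at scale $s$ by
\begin{align*}
 \Psi(s) & = N_p \norm{f}_p^p - \norm{g_s}_p^p , \\
 E(s) & = \iint \mu_s(x - y) \, G\bigl( |g_s(x)|, |f(y) - f_s(x)| \bigr) \, dy \, dx .
\end{align*}
Both are nonnegative and bounded in $s$. We also put
\[
 E^* = \sup_{s \in \dd} s^{-1/2} E(s) .
\]

\begin{proposition}\label{prop:gap}
For every $A \ge 1$ there is $p_2 > 1$ such that $A E(s) \le \Psi(s)$ whenever $1 < p \le p_2$, $f \in L^p$ and $s \in \dd$.
\end{proposition}

\begin{proof}
We claim that there is $\lambda \ge 2$ such that, for $p$ close to $1$ and all $z, w \in \C$ and $r \ge 0$,
\begin{equation}\label{eq:claim}
 A \, G(r, |w|) \le N_p B(z, w) + (\lambda |z|^p - r^p)_+ .
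\end{equation}
By~\eqref{eq:growth} and~\eqref{eq:B},
\begin{equation}\label{eq:NB}
 N_p B(z, w) \ge c_0 |w|^2 \int_0^1 (1 - \tau) (|z| + \tau |w|)^{p-2} d\tau .
\end{equation}
Choose $L \ge 1$ such that $c_0 \int_0^1 (1 - \tau) (L^{-1} + \tau)^{p-2} d\tau > A$ for $p = 1$, and hence also for $p$ close to $1$. There are three cases.

If $|w| \ge L |z|$, then~\eqref{eq:NB} gives $N_p B(z, w) \ge A |w|^p \ge A \, G(r, |w|)$.

If $|w| < L |z|$ and $\lambda |z|^p \ge 2 r^p$, then the last term in~\eqref{eq:claim} is at least $\frac12 \lambda L^{-2} |w|^p$. This suffices when $\lambda \ge 2 A L^2$.

If $|w| < L |z|$ and $\lambda |z|^p < 2 r^p$, then $|z| + |w| \le \varepsilon r$ with $\varepsilon = 2 L (2/\lambda)^{1/2}$. For large $\lambda$ we have $\varepsilon \le 1$. Since $2 - p \ge \frac12$, inequality~\eqref{eq:NB} gives $N_p B(z, w) \ge \frac12 c_0 \varepsilon^{-1/2} G(r, |w|)$. This again suffices when $\lambda$ is large, and~\eqref{eq:claim} is proved.

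Now take $z = f_s(x)$, $w = f(y) - f_s(x)$ and $r = |g_s(x)|$, and integrate~\eqref{eq:claim} against $\mu_s(x - y) \, dy \, dx$. The linear term in $B$ has integral zero, so
\[
 A E(s) \le N_p \bigl( \norm{f}_p^p - \norm{f_s}_p^p \bigr) + \int (\lambda |f_s|^p - |g_s|^p)_+ .
\]
By Theorem~\ref{thm:improved} applied to $f_s$, for $p$ close to $1$ the last integral is at most $N_p \norm{f_s}_p^p - \norm{g_s}_p^p$.
\end{proof}

The energies control the increments of both $f$ and $g_1$, measured relative to the size of $g_1$.

\begin{lemma}\label{lem:increments}
Let $g = g_1$. For every $h \in \R^d$, both
\[
 \int G\bigl( |g(x)|, |g(x + h) - g(x)| \bigr) \, dx \quad \text{and} \quad \int G\bigl( |g(x)|, |f(x + h) - f(x)| \bigr) \, dx
\]
are at most $C E^* (1 + |h|)^{\delta/2}$.
\end{lemma}

\begin{proof}
Let $D_s(x) = \int \mu_s(x - y) |f(y) - f_s(x)| \, dy$. By the convexity of $G(r, \cdot)$,
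\[
 \int G(|g_s|, D_s) \le E(s) \le E^* s^{1/2} .
\]
The kernels in Lemma~\ref{lem:kernels}(b) have integral zero. Hence $|g_{2s} - g_s|$ and $|g_s(\cdot + v) - g_s|$ are bounded by $C D_s$ when $|v| \le s^{1/\delta}$. By~\eqref{eq:doubling} and~\eqref{eq:V},
\[
 \norm{V(g_{2s}) - V(g_s)}_2 + \norm{V(g_s(\cdot + v)) - V(g_s)}_2 \le C (E^*)^{1/2} s^{1/4} .
\]
Summing a geometric series, we get
\begin{equation}\label{eq:Vs}
 \norm{V(g_s(\cdot + v)) - V(g)}_2^2 \le C E^* s^{1/2} \qquad (s \in \dd, \ |v| \le s^{1/\delta}) .
\end{equation}

Let $s$ be the least element of $\dd$ with $|h| \le s^{1/\delta}$, so that $s^{1/2} \le C (1 + |h|)^{\delta/2}$. Using~\eqref{eq:Vs} with $v = 0$ and $v = h$, we find that $\norm{V(g(\cdot + h)) - V(g)}_2^2 \le C E^* s^{1/2}$. By~\eqref{eq:V}, this is the first assertion.

For the second, let $|v| \le s^{1/\delta}$ and $x' = x + v$. By~\eqref{eq:shift} and~\eqref{eq:doubling},
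\begin{align*}
 G\bigl( |g(x)|, |f(x + h) - f(x)| \bigr) & \le 4 G\bigl( |g_s(x')|, |f(x + h) - f_s(x')| \bigr) \\
 & \quad + 4 G\bigl( |g_s(x')|, |f(x) - f_s(x')| \bigr) \\
 & \quad + C |V(g_s(x')) - V(g(x))|^2 .
\end{align*}
We integrate over $x$ and average over $v$. Since $\mu_s \ge C^{-1} s^{-d/\delta}$ on the ball of radius $2 s^{1/\delta}$, the first two terms contribute at most $C E(s)$. The third is covered by~\eqref{eq:Vs}.
\end{proof}

\section{Remainders}
\label{sec:remainders}

We call an integral operator $R$ an \emph{$M$-remainder} if its kernel satisfies
\[
 |r(x, y)| \le M \mu_1(x - y) , \qquad \int r(x, y) \, dy = 0 , \qquad \int r(x, y) \, dx = 0
\]
almost everywhere. Set
\[
 \osc_s f(x) = \int \mu_s(h) |f(x + h) - f(x)| \, dh .
\]
If an operator $W$ annihilates constants and its kernel is bounded by $L \mu_s(x - y)$, then $|W f| \le L \osc_s f$.

\begin{lemma}\label{lem:bilinear}
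If $R$ is an $M$-remainder, $f \in L^p$ and $\psi \in L^{p/(p-1)}$, then
\[
 |\av{R f, \psi}| \le C M \sum_{s \in \dd} \frac1s \int \osc_s f \cdot \osc_s \psi .
\]
\end{lemma}

\begin{proof}
For $t \ge 1$, the kernel of $R P_t$ is
\[
 \int r(x, z) \bigl( \mu_t(z - y) - \mu_t(x - y) \bigr) \, dz .
\]
By Lemma~\ref{lem:kernels}(a) and $\delta < 1$, the region $|z - x| \le t^{1/\delta}$ contributes at most
\[
 C M t^{-1/\delta} \mu_t(x - y) \int_{|v| \le t^{1/\delta}} |v| \mu_1(v) \, dv \le C M t^{-1} \mu_t(x - y) .
\]
In the remaining region $\mu_1(x - z) \le C t^{-1} \mu_t(x - z)$ by~\eqref{eq:stable}, so its contribution is at most $C M t^{-1} (\mu_{2t} + \mu_t)(x - y)$. The same estimates hold for $R^t$. Thus, for $s \in \dd$,
\[
 |R P_{2s-1} f| \le C M s^{-1} \osc_s f , \qquad |R^t P_{s-1} \psi| \le C M s^{-1} \osc_s \psi .
\]
For $s = 1$ the second bound follows directly from the definition of a remainder. The operator $\Delta_s = P_{s-1} - P_{2s-1}$ satisfies
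\[
 |\Delta_s f| \le |P_{s-1} f - f| + |P_{2s-1} f - f| \le C \osc_s f .
\]
Now let $I_s = \av{R P_{s-1} f, P_{s-1} \psi}$. Then $I_1 = \av{R f, \psi}$, the kernel bound shows that $I_s \to 0$ as $s \to \infty$, and
\[
 I_s - I_{2s} = \av{\Delta_s f, R^t P_{s-1} \psi} + \av{R P_{2s-1} f, \Delta_s \psi} .
\]
Summation over $s \in \dd$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:remainder}
If $R$ is an $M$-remainder, then
\[
 \bigl| \norm{g_1 + R f}_p^p - \norm{g_1}_p^p \bigr| \le C_M E^* .
\]
\end{proposition}

\begin{proof}
Write $g = g_1$ and $\psi = \overline{J(g)}$. Then
\[
 \norm{g + R f}_p^p - \norm{g}_p^p = p \re \av{R f, \psi} + \int B(g, R f) .
\]
By~\eqref{eq:stable}, for $s \ge 1$ we have
\begin{equation}\label{eq:moment}
 \int \mu_s(h) (1 + |h|)^{\delta/2} \, dh \le C s^{1/2} .
\end{equation}
Since $|R f| \le M \osc_1 f$, we can use~\eqref{eq:B}, \eqref{eq:doubling}, the convexity of $G(r, \cdot)$ and Lemma~\ref{lem:increments} to obtain
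\[
 0 \le \int B(g, R f) \le C_M \iint \mu_1(h) \, G\bigl( |g(x)|, |f(x + h) - f(x)| \bigr) \, dh \, dx \le C_M E^* .
\]
For the linear term, inequality~\eqref{eq:young} and Lemma~\ref{lem:increments} give
\[
 \int |f(x + h) - f(x)| \, |\psi(x + h') - \psi(x)| \, dx \le C E^* \bigl( (1 + |h|)^{\delta/2} + (1 + |h'|)^{\delta/2} \bigr) .
\]
Integrating against $\mu_s(h) \mu_s(h')$ and using~\eqref{eq:moment}, we find that
\[
 \int \osc_s f \cdot \osc_s \psi \le C E^* s^{1/2} .
\]
By Lemma~\ref{lem:bilinear}, $|\av{R f, \psi}| \le C M E^* \sum_{s \in \dd} s^{-1/2} \le C_M E^*$.
\end{proof}

The passage from one scale to the next is itself a remainder. This lets us bound all the energies by the first gap.

\begin{corollary}\label{cor:closing}
For every sufficiently large $A$ there is $p_2 > 1$ such that $A E^* \le \Psi(1)$ whenever $1 < p \le p_2$ and $f \in L^p$.
\end{corollary}

\begin{proof}
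Take $p_2$ from Proposition~\ref{prop:gap}, and let $\Phi = \sup_{s \in \dd} s^{-1/2} \Psi(s)$, which is finite. Then $E(s) \le A^{-1} \Phi s^{1/2}$ for $s \in \dd$.

By Lemma~\ref{lem:kernels}(b), $T P_2 - T P_1$ is a $C$-remainder. We apply Proposition~\ref{prop:remainder} to this operator and to the function $f(s^{1/\delta} \cdot)$. Since $T$ commutes with dilations, we obtain
\[
 \Psi(2s) - \Psi(s) = \norm{g_s}_p^p - \norm{g_{2s}}_p^p \le C \sup_{t \in \dd} t^{-1/2} E(s t) \le C A^{-1} \Phi s^{1/2} .
\]
Hence, for every $s \in \dd$,
\[
 (2s)^{-1/2} \Psi(2s) \le \frac{1 + C/A}{\sqrt2} \, \Phi .
\]
For large $A$ the factor on the right is less than $1$. It follows that $\Phi = \Psi(1)$, and so $A E^* \le \Psi(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Write $U = T P_1 + R$ as in Lemma~\ref{lem:kernels}(c), and let $\beta = U1 - \kappa$.

\emph{Lower bounds.} Here $p \in (1, \infty)$ is arbitrary. We have
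\[
 |U f - T P_1 f - \beta f| \le C_M \osc_1 f .
\]
Apply $U$ to $x \mapsto f(\varepsilon (x - y))$ and rescale. As $\varepsilon \to 0$, we have $T P_{\varepsilon^\delta} f \to T f$ and $\osc_{\varepsilon^\delta} f \to 0$ in $L^p$. Thus, uniformly in $y$,
\begin{equation}\label{eq:lower}
 \norm{T f + \beta(\varepsilon^{-1} \cdot {} + y) f}_p \le \norm{U}_p \norm{f}_p + o(1) .
\end{equation}
If $\beta = 0$, this proves that $\norm{T}_p \le \norm{U}_p$.

Suppose next that $\beta$ is periodic, has mean zero, and is not almost everywhere zero. We average the $p$-th power of~\eqref{eq:lower} over $y$ in a fundamental domain $\Omega$, equipped with normalized measure. The result is
\[
 \norm{T f(x) + \beta(y) f(x)}_{L^p(\R^d \times \Omega)} \le \norm{U}_p \norm{f}_p .
\]
Assume that $\norm{U}_p \le \norm{T}_p$, and choose unit vectors $f$ with $\norm{T f}_p \to \norm{T}_p$. In $L^p(\R^d \times \Omega)$ both $T f$ and $T f + \beta f$ have norm at most $\norm{T}_p$. By Jensen's inequality in $y$, their midpoint has norm at least $\norm{T f}_p$. Uniform convexity forces the norm of their difference to tend to zero. But that norm equals $\norm{\beta}_{L^p(\Omega)} > 0$, a contradiction.

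This proves (ii) when $U1$ is not constant. By periodicity and Fubini's theorem applied to $r$, the functions $U1$ and $U^t1$ have the same mean. So the other case of (ii) follows by transposition.

\emph{Upper bound.} Under the assumptions of (i), $R$ is a $C_M$-remainder. By Proposition~\ref{prop:remainder} and Corollary~\ref{cor:closing}, for $p$ close to $1$,
\[
 \norm{U f}_p^p \le \norm{g_1}_p^p + C_M A^{-1} \Psi(1) .
\]
We fix $A \ge 2 C_M$ large enough for Corollary~\ref{cor:closing} to apply, and conclude that
\[
 \norm{U f}_p^p \le \norm{T}_p^p \norm{f}_p^p - \tfrac12 \Psi(1)
\]
for all $f \in L^p$ and all $p$ in an interval $(1, p_2]$ that depends only on $T$, $\delta$ and $M$. If $f \ne 0$, then $\Psi(1) \ge N_p (\norm{f}_p^p - \norm{P_1 f}_p^p) > 0$ by strict convexity. Hence $\norm{U}_p = \norm{T}_p$, and the norm is not attained.

The pair $U^t$, $T^t$ satisfies the same assumptions, so the same conclusion holds for it when $p$ is close to $1$. Transposition preserves both the norm and its attainment when $p$ is replaced by the conjugate exponent. This gives the assertion for large $p$.
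\end{proof}

By Lemma~\ref{lem:reduction}, Theorem~\ref{thm:main} and Corollary~\ref{cor:mesh} follow. Corollary~\ref{cor:riesz} is the special case of Theorem~\ref{thm:main} in which $T$ is a Riesz transform.

\end{document}
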